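\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\kk}{\mathbf k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The $P=W$ conjecture for wild character varieties}
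\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $P=W$ conjecture for generic wild character varieties of $GL_n$ with unitary formal monodromy. The rank, the genus, the number of poles and the irregular types, ramified or not, are arbitrary. No tautological classes are used. We show that the Hitchin map depends asymptotically only on the valuation defined by the monodromy data. As a result, the Galois group of the field of definition of the character variety acts on the direct image complex of the Hitchin map, and we prove that Frobenius has weight $2k$ on its $k$th perverse cohomology sheaf. Corollaries include the curious hard Lefschetz theorem for these varieties and the version with fixed determinant.
\end{abstract}

\section{Introduction}

Formulas for the nabla operator are closely tied to wild character varieties, which are the spaces of monodromy and Stokes data of connections with irregular poles. For poles with regular semisimple leading term, Hausel, Mereb and Wong \cite{HMW} conjectured that their mixed Hodge polynomials come from the plethystic logarithm of a series of Macdonald polynomials, in which the total Poincar\'e rank $r$ enters through $\nabla^r$.

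For example, on the sphere with two poles the terms of that series are, up to sign,
\[\nabla^r e_n\left[\frac{X_1X_2}{(1-q)(1-t)}\right],\]
which Carlsson and Mellit \cite{CM} evaluated by counting parabolic bundles. Such counts belong to the geometry of Higgs bundles. The expected link with Stokes data is the wild version of the $P=W$ conjecture of de Cataldo, Hausel and Migliorini \cite{dCHM}: the weight filtration of the character variety should be the perverse filtration of the Hitchin map. This expectation underlies the conjectures of \cite{HMW,STZ,DDP}, which relate these varieties to Macdonald polynomials, link homology and curve counting.

In the tame case, $P=W$ was proved by Maulik and Shen \cite{MS}, by Hausel, Mellit, Minets and Schiffmann \cite{HMMS}, who also treat parabolic bundles, and by Maulik, Shen and Yin \cite{MSY}. All three proofs use the fact that tautological classes generate the cohomology. Recent preprints treat fixed determinant in composite rank \cite{OAI} and reductive groups \cite{Su}; we have not compared their methods with ours. With irregular poles, the proofs we know in the literature concern special families, such as the Painlev\'e spaces \cite{Sza} and certain cluster varieties \cite{Zha}.

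Fix a compact Riemann surface with finitely many poles. At each pole fix exponential factors, which are arbitrary Puiseux polar parts, and a unitary formal monodromy. Let $X$ be the wild character variety and $M$ the corresponding moduli space of Higgs bundles. These spaces and the usual genericity condition are defined in Section \ref{sec:prelim}.

\begin{thma}
For every generic formal type, the nonabelian Hodge homeomorphism $M\cong X$ identifies
\[P_kH^*(M,\Q)=W_{2k}H^*(X,\Q)=W_{2k+1}H^*(X,\Q)\qquad\text{for all }k.\]
\end{thma}

Unitarity corresponds to Higgs fields with vanishing graded residues, as in the tame formulation in \cite[\S1.3]{Mel}. We do not treat other residues, or singular moduli spaces.

The proof needs no generators of the cohomology and no knowledge of the supports in the decomposition theorem. It has two independent parts. The first (Theorem \ref{thm:crit}) shows that $P=W$ holds for any Lagrangian fibration which is asymptotically a function of the numbers $\log|f|$, for $f$ regular on $X$. The second (Theorem \ref{thm:trop}) shows that wild Hitchin maps have this property. When all poles are simple, this gives another proof of the original conjecture.

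As a corollary we obtain the curious hard Lefschetz theorem for wild character varieties, which Mellit \cite{Mel} proved in the tame case. We also obtain the multiplicativity of the perverse filtration, and $P=W$ with fixed determinant.

\section{Preliminary definitions and notations}
\label{sec:prelim}

Let $\Sigma$ be a compact connected Riemann surface and $D\subset\Sigma$ a finite nonempty set. At each $p\in D$ we fix a coordinate $z$ and a root $\zeta=z^{1/e}$.

\subsection{Formal types}

\begin{defn}
A \emph{formal type} $V^0$ of rank $n$ assigns to each $p\in D$ a unitary local system of rank $n$ on a punctured disc, with an orthogonal grading
\[V^0=\bigoplus_{\fa}V^0_{\fa},\qquad \fa\in\zeta^{-1}\C[\zeta^{-1}],\]
such that the monodromy permutes the summands as it permutes the functions $\fa$.

It is \emph{generic} if the product over $D$ of the determinants of the monodromies is $1$, while the same product differs from $1$ for every choice of graded local subsystems of a common rank $0<n'<n$.
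\end{defn}

We fix a generic type. We also fix graded bases of $V^0$, and a finitely generated field $\kk\subset\C$ containing the entries of its monodromy matrices.

\subsection{Stokes local systems}
\label{sec:stokes}

For a direction $\vartheta$ at $p$, write $\fb\le_\vartheta\fa$ if $\fb=\fa$, or if $\re(\fb-\fa)\to-\infty$ in a sector around $\vartheta$. This order is total except at finitely many \emph{Stokes directions}. At a Stokes direction it is the intersection of the two neighbouring total orders.

A \emph{Stokes local system of type $V^0$} is a local system $V$ on $\Sigma\setminus D$, with subsheaves $V^{\le\fa}$ on each circle of directions. Locally there must be a splitting $V=\bigoplus V_\fa$ with $V^{\le\fa}_\vartheta=\bigoplus_{\fb\le_\vartheta\fa}V_\fb$, and the associated graded local system must be isomorphic to $V^0$. This makes sense over any field containing $\kk$. It is unchanged if all $\fa$ are multiplied by a real number $R>0$.

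By genericity these objects are irreducible. Their moduli space $X$, the \emph{wild character variety}, is a smooth affine $\kk$-variety of pure dimension \cite{Boa,BY}. Its points over an algebraically closed field are the isomorphism classes. We fix a closed embedding of $X$ in an affine space and write $\|x\|$ for the Euclidean norm.

To obtain coordinates, mark finitely many directions at each pole, at least one, and including all Stokes directions. A \emph{frame} of $V$ is a basis at each marked direction that splits the filtration there. Record the transport matrices, and their inverses, along the arcs between marked directions and along fixed generators of the fundamental groupoid. The resulting tuples form an affine $\kk$-variety $\widetilde X$ with a morphism to $X$.

Call a frame \emph{normalized} if the graded parts of its arc matrices are those of $V^0$. The normalized frames form a subvariety that is smooth and surjective over $X$. So the least size of a normalized frame of $x$ is a locally bounded semialgebraic function of $x$. Hence there is a constant $A$ such that
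\begin{equation}\label{eq:lift}
\text{each $x\in X(\C)$ has a normalized frame with entries at most $(2+\|x\|)^A$.}
\end{equation}

\subsection{Higgs bundles}

We use filtered bundles in the sense of \cite{Sim}. The bundle $E^0=V^0\otimes\cO$ has a flat metric $g_0$, which filters it by order of growth. It has the Higgs field $\theta^0=\bigoplus d\fa$.

A \emph{Higgs bundle of type $V^0$} is a filtered Higgs bundle $(E,\theta)$ of parabolic degree zero that admits, near each pole, a filtered isomorphism $E\cong E^0$ with
\begin{equation}\label{eq:type}
|\theta-\theta^0|_{g_0}=O(|\zeta|^{\epsilon-1})\,|d\zeta|
\end{equation}
for some $\epsilon>0$. The orders of growth are discrete, so we may fix $\epsilon\in(0,1)$ once and for all.

By genericity a proper nonzero Higgs subbundle has nonintegral degree, so semistability and stability agree. Let $M$ be the moduli space of stable objects. The characteristic polynomial defines the Hitchin map
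\[h:M\to B=\bigoplus_{j=1}^nH^0\bigl(\Sigma,\Omega^1(lD)^{\otimes j}\bigr),\qquad l\gg0.\]
The next statement is standard (compare \cite{Mar}). We recall the argument to show that ramification plays no role in it.

\begin{prop}\label{prop:M}
The variety $M$ is smooth, quasi-projective and of pure dimension, and $h$ is proper. There is a nondegenerate holomorphic two-form on $M$ for which the Hamiltonian vector fields of the components of $h$ are tangent to the fibres of $h$.
\end{prop}

\begin{proof}
Yokogawa \cite{Yok} constructs a quasi-projective moduli space of semistable filtered $\Omega^1(lD)$-twisted Higgs bundles, proper over $B$. To apply this we perturb the weights to rational numbers, which by genericity does not change $M$. Condition \eqref{eq:type} puts the polar part of $\theta$ in one orbit of the filtered automorphism group, so $M$ is a locally closed subvariety.

It is also closed. The condition that the eigenvalues are $d\fa+O(|\zeta|^{\epsilon-1})d\zeta$ is closed in $B$. Where it holds, Hensel's lemma writes the corresponding spectral projectors $\pi_\fa$ as polynomials in $\theta$, with coefficients depending continuously on $h$. Apart from locally constant invariants, \eqref{eq:type} says that the $\pi_\fa$ preserve the filtration and that $\theta-\sum d\fa\,\pi_\fa$ has order at least $\epsilon-1$. These conditions are closed.

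Let $\mathcal E$ be the sheaf of filtered endomorphisms. Its Serre dual $\mathcal E'$ is the sheaf of endomorphism-valued forms satisfying the bound in \eqref{eq:type}. Deformations are governed by the complex $\mathcal E\to\mathcal E'+[\theta,\mathcal E]$. Its Serre dual is
\[\{\psi\in\mathcal E:[\theta,\psi]\in\mathcal E'\}\to\mathcal E',\]
which is a quasi-isomorphic subcomplex. Thus $\mathbb H^0=\C$ by stability, $\mathbb H^2=\C$ is detected by the trace, and the obstructions vanish. So $M$ is smooth, its dimension is given by Riemann--Roch, and Serre duality gives the two-form.

Finally, the Hamiltonian field of the value of $\tr\theta^j$ at a point outside $D$ is represented by a \v Cech cocycle proportional to $\theta^{j-1}$. It commutes with $\theta$, so it does not change $h$.
\end{proof}

Locally on $M$ there is a universal family, and the isomorphisms in \eqref{eq:type} can be chosen continuously. So \eqref{eq:type} is uniform on compact subsets of $M$.

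\subsection{The correspondence}

We use wild nonabelian Hodge theory in the following form. It is due to Simpson \cite{Sim} for simple poles, to Sabbah \cite{Sab} and Biquard--Boalch \cite{BB} for irregular poles, and to Mochizuki \cite{Moc11,Moc21} in this generality.

\begin{thm}\label{thm:nah}
Let $(E,\theta)\in M$ and $R>0$. There is a Hermitian metric $g$ on $E|_{\Sigma\setminus D}$, unique up to a constant, such that
\[\nabla=\nabla_g-\tfrac R2(\theta+\theta^*)\]
is flat, and such that $g$ and $g_0$ differ by factors $O(|z|^{-\delta})$ for every $\delta>0$. Here $\nabla_g$ is the Chern connection. Let $V^{\le\fa}$ consist of the flat sections with $|v|_g=O(e^{R\re\fa}|z|^{-A})$ for some $A$. This defines a Stokes local system of type $V^0$, and the resulting map $\Phi_R:M\to X(\C)$ is a bijection.

Moreover, a harmonic bundle on $\Sigma\setminus D$ with meromorphic characteristic polynomial extends, by order of growth, to a filtered Higgs bundle of degree zero.
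\end{thm}

From now on $\nabla$ denotes this connection. We prove in Proposition \ref{prop:homeo} that the $\Phi_R$ form a continuous family of homeomorphisms. In particular they all induce the same map on cohomology.

If $\dim M=2d$, we put $\cK=Rh_*\Q$ and $\cP_k={}^p\mathcal H^{d+k}(\cK)$. The perverse filtration is
\[P_kH^*(M)=\im\bigl(H^*(B,{}^p\tau_{\le d+k}\cK)\to H^*(M)\bigr).\]
By the decomposition theorem \cite{BBD}, $\cK\cong\bigoplus\cP_k[-d-k]$, and each $\cP_k$ is a sum of intersection complexes.

\subsection{Examples}

\begin{example}
If every $\fa$ is zero, $X$ is a tame character variety. One pole with monodromy $e^{2\pi i/n}\mathrm{Id}$ gives the variety of \cite{dCHM}. Taking $n$ functions $\fa=a_jz^{-r}+\cdots$ with distinct $a_j$ at the irregular poles gives the varieties of \cite{HMW}.
\end{example}

\begin{example}
Take one pole on $\mathbb P^1$, with the $n$ conjugates of $z^{-(m+n)/n}$, where $m$ and $n$ are coprime. Then $X$ is the torus quotient of the top positroid variety in $\mathrm{Gr}(n,m+n)$ \cite{STWZ}. Galashin and Lam \cite{GL} showed that its mixed Hodge polynomial is the rational $q,t$-Catalan number.
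\end{example}

\section{Motivation}

In rank one, $X$ is an algebraic torus. After a real linear change of coordinates on the base, the Hitchin map becomes
\[h\circ\Phi_R^{-1}(x)=R^{-1}(\log|x_1|,\ldots,\log|x_{2d}|).\]
This map is not algebraic. However, as $R\to\infty$ its fibres become deleted neighbourhoods of strata at infinity. The cohomology of such a neighbourhood carries a Galois action, although the Galois group does not act continuously on it. The following definition isolates what is needed in general.

\begin{defn}\label{def:trop}
Let $X$ be an affine $\kk$-variety and $B$ a vector space. A continuous map $\chi:X(\C)\times[1,\infty)\to B$ is \emph{tropical} if the following hold for sequences $(x_i,R_i)$ with $R_i\to\infty$.
\begin{enumerate}
\item[(T1)] The sequence $\chi(x_i,R_i)$ is bounded if and only if $\log^+\|x_i\|=O(R_i)$.
\item[(T2)] If $\chi(x_i,R_i)\to b$ and the limits $\lim|f(x_i)|^{1/R_i}$ exist for all $f\in\kk[X]$, then $b$ depends only on these limits.
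\end{enumerate}
\end{defn}

For a tropical map, the Galois actions on the fibres assemble to an action on $\cK\otimes\Ql$. Any endomorphism of this complex preserves the perverse filtration, and its eigenvalues can be computed at one point of each support.

The idea that the Hitchin map is a tropicalization at infinity is that of the geometric $P=W$ conjecture of Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. Its non-archimedean side is developed in \cite{KS,MMS}. Property (T2) is a uniqueness statement for harmonic maps to buildings, in the tradition of \cite{GS,DDW,KNPS,Moc16}.

\section{Main results}

\subsection{Main theorems}

\begin{thm}\label{thm:crit}
Let $X$ be a smooth affine variety over a finitely generated field $\kk\subset\C$. Let $h:M\to B$ be a morphism to a complex vector space, with the properties listed in Proposition \ref{prop:M}. Suppose that $(m,R)\mapsto(\Phi_R(m),R)$ is a homeomorphism $M\times[1,\infty)\to X(\C)\times[1,\infty)$, and that
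\[\chi(x,R)=h(\Phi_R^{-1}(x))\]
is tropical. Then $P_kH^*(M)=W_{2k}H^*(X)=W_{2k+1}H^*(X)$ for all $k$.
\end{thm}

\begin{thm}\label{thm:trop}
For every generic formal type, the maps $\Phi_R$ of Theorem \ref{thm:nah} satisfy the hypotheses of Theorem \ref{thm:crit}.
\end{thm}

Together these prove Theorem A. We give two consequences before turning to the proofs.

\begin{cor}
For a generic formal type, $H^*(X)$ has only even weights, and the perverse filtration on $H^*(M)$ is multiplicative. If $\eta$ is an ample class on $M$, then
\[\eta^k:\Gr^W_{2d-2k}H^j(X)\longrightarrow\Gr^W_{2d+2k}H^{j+2k}(X)\]
is an isomorphism for all $j$ and all $k\ge0$.
\end{cor}

\begin{proof}
The weight filtration is multiplicative, and the perverse filtration satisfies the relative hard Lefschetz theorem.
\end{proof}

\begin{cor}
Suppose that $\tr\theta^0=0$. Fix a unitary local system $\Lambda$ of rank one with local monodromies $\det V^0$. Then $P=W$ holds for the subvarieties $\{\det V\cong\Lambda\}\subset X$ and $\{\det E\cong\Lambda\otimes\cO,\ \tr\theta=0\}\subset M$.
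\end{cor}

\begin{proof}
The maps $\Phi_R$ commute with determinants, so they match these smooth subvarieties. Proposition \ref{prop:M} holds for the second one, using the traceless summand of the deformation complex. After enlarging $\kk$, properties (T1) and (T2) pass to closed subvarieties.
\end{proof}

The rest of this section proves Theorem \ref{thm:crit}. Enlarging $\kk$ and passing to a component, we assume that $X(\C)$ is connected and that $X$ has a $\kk$-point $x_0$.

\subsection{The Galois action}

Let $X'=X\times\mathbb G_m$, and let $s$ be the second coordinate. On the part of $X'(\C)$ where $|s|<e^{-1}$ we put $R=-\log|s|$, so that $\chi$ is defined there.

\begin{defn}
A \emph{model} is a $\kk$-variety $\cU$ containing $X'$ as a dense open subset, such that $s$ extends to a function on $\cU$ and $Y=\cU\setminus X'$ is its zero set. It \emph{covers} a compact set $K\subset B$ if every sequence in $X'(\C)$ with $s\to0$ and $\operatorname{dist}(\chi,K)\to0$ has a subsequence converging in $\cU(\C)$.
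\end{defn}

The models covering $K$ form a directed system, since one can take the closure of $X'$ in the product of two of them.

\begin{lem}\label{lem:sandwich}
Let $K\subset U\subset B$, with $K$ compact and $U$ open. There are a model $\cU$ covering $K$ and an open neighbourhood $O$ of $Y(\C)$ in $\cU(\C)$ such that $\chi(O\setminus Y)\subset U$.
\end{lem}

\begin{proof}
The space $T=[0,\infty]^{\kk[X]}$ is compact and metrizable, because $\kk[X]$ is countable. Put $\tau(x,R)=(|f(x)|^{1/R})_f\in T$. Let $T_K$ be the set of limits of $\tau$ along sequences with $R\to\infty$ and $\operatorname{dist}(\chi,K)\to0$. Let $T'$ be the set of limits along sequences with $R\to\infty$ and $\chi\notin U$. Both are compact.

By (T1), the points of $T_K$ have finite coordinates. Suppose that one of them lies in $T'$. By (T1) again, $\chi$ is bounded along the second sequence, so it has a limit point outside $U$. This contradicts (T2). Hence $T_K\cap T'=\emptyset$.

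We can therefore cover $T_K$ by finitely many boxes, each defined by finitely many inequalities $\tau_f<e^a$ or $\tau_f>e^a$ with $a\in\Q$, such that no point of $T'$ satisfies all the weak inequalities of a box. In each box we include upper bounds for a set of generators of $\kk[X]$, with integral $a$. Replacing the other $f$ by powers, we assume that every $a$ is an integer. Note that
\[|fs^a|=(\tau_fe^{-a})^R.\]

Take the closure of $X'$ in $\mathbb A^1\times\prod\mathbb P^1$, embedded by $s$ and the functions $fs^a$ that occur. Each box defines a Zariski open subset of this closure, by $fs^a\ne\infty$ for its upper bounds and $fs^a\ne0$ for its lower bounds. The union $\cU$ of these subsets and $X'$ is a model.

If $\tau$ tends to a point of a box, the functions $fs^a$ of that box tend to $0$ and $\infty$ respectively. So $\cU$ covers $K$. Conversely, along a sequence converging to a point of $Y$, every limit of $\tau$ satisfies the weak inequalities of some box. So $\chi\in U$ eventually along that sequence.
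\end{proof}

Fix a prime $\ell$, and write $\cK_\ell=\cK\otimes\Ql$. Suppose that finitely many $\kk$-varieties have been spread out over a finitely generated ring. A \emph{Frobenius element} for them is an element $\varphi\in\Aut(\C/\kk)$ lifting the geometric Frobenius at a closed point of good reduction, with residue field $\mathbb F_q$. An eigenvalue has \emph{weight} $w$ if it is algebraic and all its conjugates have absolute value $q^{w/2}$.

\begin{prop}\label{prop:galois}
The group $\Aut(\C/\kk)$ acts on $\cK_\ell$, in the derived category of sheaves on $B$ with its classical topology. The action preserves the cup product and has the following properties.
\begin{enumerate}
\item For compact $K$, the restriction $H^*(X,\Ql)\to H^*(K,\cK_\ell)$ is equivariant.
\item $H^{4d}_c(B,\cK_\ell)\cong\Ql(-2d)$.
\item Given finitely many fibres $F$ of $h$, there is a Frobenius element whose eigenvalues on $H^*(X)$ and on each $H^*(F)$ have integral weights. The filtration by weights is $W$ on $H^*(X)$, and is defined over $\Q$ on $H^*(F)$. The weights on $H^1(F)$ are at most $2$.
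\end{enumerate}
\end{prop}

\begin{proof}
For a model, with inclusion $j:X'\to\cU$, put
\[G(\cU)=\Bigl(\operatorname*{holim}_mR\Gamma_{\text{\'et}}\bigl(Y_\C,Rj_*\Z/\ell^m\bigr)\Bigr)\otimes\Q.\]
Computed with Godement resolutions, this is a differential graded algebra with a Galois action, strictly functorial in $\cU$. By Artin's comparison theorem it is naturally quasi-isomorphic to
\[R\Gamma(Y(\C),Rj_*\Ql)=\varinjlim_OR\Gamma(O\setminus Y,\Ql),\]
where $O$ runs over the open neighbourhoods of $Y(\C)$. Let $G(K)$ be the direct limit of the $G(\cU)$ over the models covering $K$.

By the definition of covering, each set $O\setminus Y$ in this limit contains a set
\[\{\chi\in U,\ |s|<\delta\}\cong h^{-1}(U)\times\{0<|s|<\delta\},\]
where $U$ is a neighbourhood of $K$. By Lemma \ref{lem:sandwich}, each set of the second kind contains one of the first. Therefore
\[G(K)\simeq R\Gamma(h^{-1}(K)\times S^1,\Ql),\]
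naturally in $K$ and compatibly with products. Sheafifying $U\mapsto G(\overline U)$ on bounded open sets, we obtain a multiplicative action on $\cK_\ell\oplus\cK_\ell\,\varepsilon$, where $\varepsilon$ generates $H^1(\mathbb G_m)$. Since $\varepsilon$ is an eigenvector, the action descends to the quotient $\cK_\ell$. Property (1) holds because $H^*(X)\to H^*(G(\cU))$ is equivariant.

For (2), put $\Gamma=\{x_0\}\times\mathbb G_m$. By (T1) there is a closed ball $K$ whose interior contains the closure of $\chi(x_0,[1,\infty))$. By Lemma \ref{lem:sandwich}, $\Gamma$ is closed in all sufficiently fine models covering $\partial K$. So restriction defines an equivariant map
\[\Ql(-2d)=H^{4d}_\Gamma(X',\Ql)\longrightarrow H^{4d}(K,\partial K;\cK_\ell)\longrightarrow H^{4d}_c(B,\cK_\ell).\]
It sends the cycle class to the class of a point of $M$, so it is an isomorphism.

For (3), $H^*(F)$ is finite dimensional, so it is a quotient of $H^*(G(\cU))$ for a single model. The quotient map is equivariant and defined over $\Q$. The triangle
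\[R\Gamma(\cU)\to R\Gamma(X')\oplus R\Gamma(Y)\to R\Gamma(Y,Rj_*\Q)\to\]
identifies $H^*(G(\cU))$, up to a shift, with the relative cohomology of the morphism $X'\sqcup Y\to\cU$. For the cohomology of a variety or of a morphism, Frobenius weights give the rational weight filtration of Hodge theory \cite{Del74,Del75}.

For the last bound we may assume, by resolution of singularities, that $\cU$ is smooth and $Y$ has normal crossings. Then $H^1(G(\cU))$ is built from $H^1(Y)$, which has weights at most $2$, and a subspace of $H^0(Y,R^1j_*\Ql)$, which has weight $2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}

Let $\eta$ be the class of an ample line bundle on $M$. Since $X$ is affine, $H^j(M)=0$ for $j>2d$. The top power of $\eta$ on a projective variety is nonzero, so the fibres of $h$ have dimension at most $d$. The Hamiltonian fields of $h$ span isotropic subspaces, so $dh$ has rank at most $d$.

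It follows that $h(M)$ has dimension $d$ and that every fibre has pure dimension $d$. The Hamiltonian fields trivialize the tangent bundle of a general fibre, which is therefore a disjoint union of abelian varieties.

Let $Z$ be the support of a simple summand of some $\cP_k$, and write $\dim Z=r=d-c$. Choose a general linear map $t:B\to\C^r$ and a general point $b\in Z$. Then $t(b)$ is a regular value of $t\circ h$, and $S=t^{-1}(t(b))$ is a normal slice to $Z$ at $b$. Put $M_S=h^{-1}(S)$, a smooth variety of dimension $d+c$. Let $F=h^{-1}(b)$, with its reduced structure, and define
\[L^j=\im\bigl(H^j_F(M_S,\Q)\to H^j(F,\Q)\bigr).\]

For an intersection complex with positive-dimensional support, the map from costalk to stalk vanishes in cohomology. So $L^j$ is the fibre at $b$ of the local system that defines the summand of $\cP_{j-c}$ with support $Z$. This identification is compatible with endomorphisms of $\cK_\ell$.

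The space $L$ is an ideal in $H^*(F)$, and the intersection form of $M_S$ induces perfect pairings
\begin{equation}\label{eq:pair}
(\ ,\ ):L^j\times L^{2d+2c-j}\to\Q.
\end{equation}
In particular $L^j=0$ unless $2c\le j\le2d$. The second part of the next lemma is a form of Ng\^o's freeness theorem \cite[\S7]{Ngo}. We prove it without a group scheme.

\begin{lem}\label{lem:ngo}
The form $(x,\eta^ry)$ on $L^{2c}$ is definite. For $j>2c$ we have $L^j=H^1(F)\cdot L^{j-1}$.
\end{lem}

\begin{proof}
The space $L^{2c}$ is spanned by the classes of the components of $F$, so it has Hodge type $(c,c)$. For the map $M_S\to S$ it lies in perverse degree $-r$, and it is primitive because $L^{2d+2}=0$. So the first claim is the Hodge--Riemann relation for a projective morphism \cite[Th\'eor\`eme 5.3.1]{Sai}.

Let $\widetilde F\to F$ be a functorial resolution, and let $a:\widetilde F\to M_S$ be the induced map. In Deligne's mixed Hodge structures, $H^j_F(M_S)$ has weights at least $j$, and its part of weight $j$ comes from $\widetilde F$. Dually, $H^j(F)$ has weights at most $j$, and its quotient of weight $j$ embeds in $H^j(\widetilde F)$. So pullback identifies $L$ with the Hodge substructure $\im(a^*a_*)$ of $H^*(\widetilde F)$. We now use complex coefficients.

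Let $v_1,\ldots,v_r$ be the Hamiltonian fields of $t\circ h$. They are tangent to $M_S$ and $F$, they are linearly independent at every point of $F$, and they lift to $\widetilde F$. Contraction with them gives anticommuting derivations $\iota_i$ of Dolbeault cohomology, of type $(-1,0)$. Up to sign, these commute with the pullback of forms and the pushforward of currents along $a$. So they preserve $L$.

The classes $\alpha_i=\iota_i\eta\in H^{0,1}(\widetilde F)$ come from $H^1(F,\cO_F)$. The image of this space is the Lie algebra of the image of $\Pic^0(F)$ in $\Pic^0(\widetilde F)$. That is an abelian variety, so its Lie algebra is spanned by the image of $\pi_1\Pic^0(F)=H^1(F,\Z)$. The image of $H^1(F)$ in $H^1(\widetilde F)$ is a Hodge substructure, so it contains $\alpha_i$ and $\bar\alpha_i$. Multiplication by these classes therefore preserves $L$.

We claim that the locally constant matrix $Q=(\iota_i\bar\alpha_j)$ is invertible. If not, then on some component of $\widetilde F$ there is a nontrivial combination $v$ of the $v_i$ with $\iota_v\bar\alpha=0$, where $\alpha=\iota_v\eta$. Contracting the identity $\bar\alpha\eta^d=0$ gives $\bar\alpha\alpha\eta^{d-1}=0$. Here $\bar\alpha$ is a holomorphic one-form, and $\eta$ is represented by a semipositive form that is generically positive. So $\alpha=0$.

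This means that $v$ lifts to the line bundle with class $\eta$. Its flow then acts linearly on a projective embedding of the normalization of a component of $F$. By Borel's fixed point theorem $v$ has a zero on $F$, which is a contradiction. The claim follows.

The entries of $Q$ are anticommutators of operators preserving $L$. They generate a finite-dimensional algebra, which contains the entries of $Q^{-1}$. So the classes $\beta_i=\sum_j\bar\alpha_j(Q^{-1})_{ji}$ satisfy $\beta_iL\subset H^1(F)\cdot L$ and $\iota_i\beta_j=\delta_{ij}$. These are the Clifford relations, and they give
\[L=\textstyle\bigwedge(\beta_1,\ldots,\beta_r)\otimes L_0,\qquad L_0=L\cap\bigcap_i\ker\iota_i.\]
If $x\in L_0$ is nonzero of type $(p,p')$, then $\beta_1\cdots\beta_rx\ne0$, so $p\le d-r=c$. Hence $L^{p,p'}\subset H^1(F)\cdot L$ when $p>c$. By conjugation the same holds when $p'>c$. One of these cases occurs whenever $p+p'>2c$.
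\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Choose a point $b$ as above for each support, and a Frobenius element $\varphi$ for their fibres as in Proposition \ref{prop:galois}. We show that $\varphi$ has weight $2k$ on $\cP_k$. Equivalently, we show that it has weight $2(j-c)$ on each $L^j$.

The pairing \eqref{eq:pair} is the cup product followed by the Gysin map $H^{2d+2c}_b(S,\cK_\ell)\to H^{4d}_c(B,\cK_\ell)$. This map commutes with endomorphisms of $\cK_\ell$. So Proposition \ref{prop:galois}(2) gives
\begin{equation}\label{eq:dual}
(\varphi x,\varphi y)=q^{2d}(x,y).
\end{equation}

First let $c=0$. Then $L=H^*(F)$, and $F$ is a union of abelian varieties. A power of $\varphi$ preserves the cohomology ring of each component. By \eqref{eq:dual}, the top class of a component has weight $4d$. This class spans the determinant of the $2d$-dimensional space $H^1$, whose weights are at most $2$. So they all equal $2$, and $L^j$ has weight $2j$.

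Next we show that $H^1(F)$ has weight $2$ for every fibre. Summands with $c\ge1$ contribute only in degrees at least $2c$. The summand of $\cP_0$ with full support is isomorphic to that of $\cP_{2d}$, by multiplication by $\eta^d$. Its stalks are concentrated in one degree, since $R^jh_*\Q=0$ for $j>2d$. So $H^1(F)$ comes entirely from the summand of $\cP_1$ with full support, and this has weight $2$.

Now let $c$ be arbitrary. The weights on $H^2(X)$ are at most $4$, so multiplication by $\eta^r$ raises weights by at most $4r$. If $x\in L^{2c}$ has weights less than $2c$, then \eqref{eq:dual} gives $(x,\eta^rx)=0$, because $4c+4r=4d$. The subspace of such $x$ is defined over $\Q$ and the form is definite, so this subspace is zero.

Thus $L^{2c}$ has weights at least $2c$. By Lemma \ref{lem:ngo}, $L^j$ has weights at least $2c+2(j-2c)=2(j-c)$. Applying this bound to $L^{2d+2c-j}$ and using \eqref{eq:dual} gives the opposite inequality.

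Finally, $\varphi$ acts on $H^*(B,\cK_\ell)=H^*(X,\Ql)$ as the usual Frobenius, by Proposition \ref{prop:galois}(1) for a large $K$. It preserves $P$, and it has weight $2k$ on $\Gr^P_k$. This proves the theorem.
\end{proof}

\section{Harmonic bundles}

In this section we prove Theorem \ref{thm:trop}. We take $R\ge1/2$ and $(E,\theta)\in h^{-1}(K)$, for a compact set $K\subset B$. Positive constants $c,C$ may depend on $K$, but not on $(E,\theta)$ or $R$. Norms refer to the harmonic metric $g$.

\subsection{Estimates}

In a local coordinate, which is $\zeta$ near a pole, let $f$ be the coefficient of $\theta$. By \eqref{eq:type}, on a fixed punctured disc the eigenvalues of $f$ form clusters around the derivatives $\fa'$, at mutual distances at least $c|\zeta|^{-2}$. Let $\pi_\fa$ be the spectral projectors, and put $\nu=f-\sum\fa'\pi_\fa$.

The following estimates are those of Simpson and Mochizuki \cite{Sim,Moc11,Moc16}. We give the proof because we need them uniformly in $R$ up to the poles.

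\begin{prop}\label{prop:est}
\leavevmode
\begin{enumerate}
\item On each compact subset of $\Sigma\setminus D$ we have $|\theta|\le C$.
\item On a fixed punctured disc around each pole,
\[|\nu|\le C|\zeta|^{\epsilon-1},\qquad|\pi_\fa-\pi_\fa^*|+|\nabla\pi_\fa|\le Ce^{-cR/|\zeta|}.\]
\item Let $R\to\infty$ and $h(E,\theta)\to b$ along a sequence. Take a disc in $\Sigma\setminus D$ on which the distinct roots $\lambda_a$ of $b$ are holomorphic and nowhere equal, and let $\pi_a$ be the projectors of the clusters around them. Then $\pi_a-\pi_a^*$, $\nabla\pi_a$ and $\theta-\sum\lambda_a\pi_a$ tend to zero locally uniformly.
\end{enumerate}
\end{prop}

\begin{proof}
If $u$ is a holomorphic endomorphism commuting with $f$, Hitchin's equation gives Simpson's inequalities
\begin{equation}\label{eq:bochner}
\Delta|u|^2\ge cR^2|[f^*,u]|^2,\qquad\Delta\log|u|^2\ge cR^2|[f^*,u]|^2/|u|^2.
\end{equation}
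Recall also that $|[u,u^*]|\ge c(|u|^2-\sum|\mu_j|^2)$ for a matrix with eigenvalues $\mu_j$. Taking $u=f$ gives $\Delta\log|f|^2\ge c|f|^2$ wherever $|f|$ is large, and (1) follows from the Ahlfors lemma.

For (2), the resolvent integral and \eqref{eq:type} give $|\pi_\fa|_{g_0}=O(1)$ and $|\nu|_{g_0}=O(|\zeta|^{\epsilon-1})$. So the subharmonic functions $\log|\pi_\fa|$ and $\log|\nu|+(1-\epsilon)\log|\zeta|$ are at most $o(\log|\zeta|^{-1})$ at the pole. On a fixed circle they are at most $C$, by (1). The maximum principle gives $|\pi_\fa|\le C$ and the bound on $\nu$.

On a smaller fixed disc, $\operatorname{ad}f$ therefore has an inverse of norm at most $C|\zeta|^2$ on the off-diagonal blocks. Let $\pi=\pi_\fa$, and put
\[w=|\pi|^2-\operatorname{rank}\pi=\tfrac12|\pi-\pi^*|^2.\]
Then
\[|[f,\pi^*]|\ge c|\zeta|^{-2}|[\pi,\pi^*]|\ge c|\zeta|^{-2}\sqrt w,\]
so $\Delta w\ge cR^2|\zeta|^{-4}w$ by \eqref{eq:bochner}. Comparison with a radial solution on a disc of radius $|\zeta|/2$ gives $w\le Ce^{-cR/|\zeta|}$.

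It follows that $[f^*,\pi]=[f^*,\pi-\pi^*]$ is exponentially small. The connection Laplacian of $\pi$ is a multiple of $R^2[f,[f^*,\pi]]$. So $\pi-\pi^*$ and its Laplacian are both exponentially small, while the curvature is bounded by a power of $R/|\zeta|$. The interior gradient estimate, on a disc whose radius is a power of $|\zeta|/R$, now bounds $\nabla_g(\pi-\pi^*)$. Its $(1,0)$ part is $\nabla_g\pi$. This proves (2), after decreasing $c$.

For (3), the $\pi_a$ and the inverse of $\operatorname{ad}f$ on the off-diagonal blocks are bounded, by (1). The same argument shows that $\pi_a-\pi_a^*$ and $\nabla\pi_a$ are $O(e^{-cR})$. Now let $\nu$ be the coefficient of $\theta-\sum\lambda_a\pi_a$. It is bounded, its eigenvalues tend to zero, and $[f^*,\nu]=[\nu^*,\nu]+o(1)$. So for each $\delta>0$ we eventually have $\Delta|\nu|^2\ge cR^2\delta^2$ wherever $|\nu|^2\ge\delta$.

For a fixed large $C$, the function $|\nu|^2-C|z-z_0|^2$ attains its maximum in the interior of a small disc around $z_0$. At that point $\Delta|\nu|^2\le4C$, so $|\nu|^2<\delta$ there for large $R$. Hence $|\nu(z_0)|^2<\delta$.
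\end{proof}

\subsection{Flat sections}

In the situation of (2) or (3), put $E_a=\im\pi_a$. Near a pole, we let $a$ stand for $\fa$ and put $\lambda_a=d\fa$. Let $\delta$ bound $|\theta-\lambda_a|$ on each $E_a$, and let $\kappa$ bound each $|\nabla\pi_a|$. For a flat section $v$ we have $\nabla(\pi_av)=(\nabla\pi_a)v$, so
\begin{equation}\label{eq:growth}
\bigl|\,d|\pi_av|-R\,|\pi_av|\re\lambda_a\,\bigr|\le R\delta|\pi_av|+\kappa|v|.
\end{equation}

Fix a small $\beta>0$. Call a unit speed path $\gamma$ \emph{progressive} if there are an order on the indices and a positive function $\mu$ on $\gamma$ such that
\[\re(\lambda_b-\lambda_a)(\dot\gamma)\ge\mu\quad(a<b),\qquad\delta\le\mu/4,\qquad\kappa\le\beta R\mu/16n.\]
We allow two kinds of path. If $\gamma$ is compact, let $V^{\le a}$ be the parallel transport of $\bigoplus_{b\le a}E_b$ from its endpoint. If $\gamma$ runs into a pole along a non-Stokes ray, we require $\mu\ge c|\zeta|^{-2}$, and we let $V^{\le a}$ be the Stokes filtration. In both cases, let $V^{\ge a}$ be the transport of $\bigoplus_{b\ge a}E_b$ from the initial point.

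\begin{lem}\label{lem:cone}
For a progressive path, the spaces $V_a=V^{\le a}\cap V^{\ge a}$ split the filtration $V^{\le a}$. Along the whole path,
\[\sum_{b\ne a}|\pi_bv|\le4\beta|\pi_av|\qquad(v\in V_a).\]
\end{lem}

\begin{proof}
For a flat section $v$, put $x=\sum_{b>a}|\pi_bv|$ and $y=\sum_{b\le a}|\pi_bv|$. By \eqref{eq:growth},
\[(\log x/y)'\ge R\mu/2-n\kappa(x+y)^2/xy.\]
This is positive when $\beta\le x/y\le1/\beta$. So each of the inequalities $x\ge\beta y$ and $y\le\beta x$ persists once it holds. In particular $y\le\beta x$ on $V^{\ge a+1}$.

We also have $x\le\beta y$ on $V^{\le a}$. For a compact path this is because $x=0$ at the endpoint. For a path into a pole, the inequality $x\ge\beta y$ would give $(\log x)'\ge R\re\lambda_a(\dot\gamma)+R\mu/2$ from then on. This growth is too fast for a section of $V^{\le a}$.

The two bounds give the stated inequality. Since $\beta$ is small, the $V_a$ are independent. They span because $\dim V_a\ge\operatorname{rank}E_a$.
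\end{proof}

By Proposition \ref{prop:est}(2), every non-Stokes ray is progressive from some point $z_1$ on, and $z_1$ depends only on the ray and on $K$. The functions $\delta$ and $\kappa$ have bounded integrals along it. So Lemma \ref{lem:cone} and \eqref{eq:growth} give, for $v_\fa\in V_\fa$,
\begin{equation}\label{eq:ray}
\log\Bigl|\sum v_\fa\Bigr|_z=\max_\fa\bigl(\log|v_\fa|_{z_1}+R\re\fa(z)\bigr)+O(R),
\end{equation}
uniformly along the ray.

\begin{prop}\label{prop:frame}
There is a fixed point on each marked ray with the following property. The Stokes local system $x=\Phi_R(E,\theta)$ has a frame whose bases, and their dual bases, have norms at most $C$ at these points. Its transport matrices have norms at most $e^{CR}$. In particular $\log^+\|x\|\le CR$.
\end{prop}

\begin{proof}
Take $\zeta_0$ on a marked ray. For a small $\sigma>0$, consider the two paths
\[\zeta_\pm(t)=\zeta_0\exp\bigl(-t\pm i\sigma\min(t,1)\bigr),\qquad t\ge0.\]
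Let $u\zeta^{-m}$ be the leading term of a difference $\fa-\fb$, and let $\psi$ be the argument of $u\zeta_0^{-m}$. The derivative of $\re(u\zeta_\pm^{-m})$ is a positive multiple of
\[|\zeta|^{-m}\cos\bigl(\psi\mp(m\sigma t+\arctan\sigma)\bigr)\ \ (t<1),\qquad|\zeta|^{-m}\cos(\psi\mp m\sigma)\ \ (t>1).\]
For small $\sigma$, these cosines have one sign along each path and are bounded away from zero. If $|\zeta_0|$ is small the lower terms are negligible, and both paths are progressive.

By Lemma \ref{lem:cone}, the Stokes flags on the two sides of the marked direction are, at $\zeta_0$, within $O(\beta)$ of the two flags formed from the $E_\fa$ in the corresponding orders. The two pairs of flags have the same relative position, because the Stokes filtration splits at the marked direction.

The orbit map from $GL_n(\C)$ onto the pairs of flags in a given relative position is open. So, if $\beta$ was chosen small enough, a matrix close to the identity carries one pair to the other. Apply it to orthonormal bases of the $E_\fa$. The resulting basis splits both Stokes flags, and so it splits the filtration at the marked direction.

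The transport matrices are computed along fixed compact paths, so they are bounded by Proposition \ref{prop:est}(1).
\end{proof}

\begin{prop}\label{prop:homeo}
The map $(m,R)\mapsto(\Phi_R(m),R)$ is a homeomorphism $M\times(\frac12,\infty)\to X(\C)\times(\frac12,\infty)$.
\end{prop}

\begin{proof}
It is a bijection between manifolds of pure dimension. By Baire's theorem and invariance of domain, it suffices to prove continuity. Let $(m_i,R_i)\to(m,R)$; we may pass to subsequences freely.

By Proposition \ref{prop:est}(1), Uhlenbeck compactness and elliptic regularity, the harmonic bundles $(E_i,\theta_i,g_i)$ converge on compact subsets of $\Sigma\setminus D$, up to unitary gauge. The limit is a harmonic bundle $E'$ with characteristic polynomial $h(m)$. We first identify it with the harmonic bundle of $m=(E,\theta)$.

In a local universal family, choose reference metrics on the $E_i$ that converge to one on $E$ and equal $g_0$ near $D$. Let $u_i$ be the logarithm of the norm of the identity of $E_i$, from the reference metric to $g_i$. Its Laplacian is bounded below in terms of the two curvatures. So $\Delta u_i\ge-C$ away from $D$, and $\Delta u_i\ge-C|\zeta|^{2\epsilon-2}$ near $D$ by Proposition \ref{prop:est}(2). Also $u_i=o(\log|\zeta|^{-1})$. Thus, locally on all of $\Sigma$, $u_i$ is the sum of a subharmonic function and a fixed continuous function.

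Rescale $g_i$ so that $\sup u_i=0$. Then the $u_i$ are bounded in $L^1$. So the identity maps converge to a nonzero bounded holomorphic map $E\to E'$ that commutes with the Higgs fields. Both filtered bundles have rank $n$ and degree zero, and $E$ is stable. So this map is an isomorphism.

The frames of Proposition \ref{prop:frame} converge to bases of the limiting local system. The estimate \eqref{eq:ray} is uniform, so the limit bases split its Stokes filtrations. Hence $\Phi_{R_i}(m_i)\to\Phi_R(m)$.
\end{proof}

\subsection{Harmonic norms}

Let $\mathbb K\supset\kk$ be a field with a non-archimedean absolute value that is trivial on $\kk$. A \emph{norm} on a $\mathbb K$-vector space will mean an ultrametric norm with an orthogonal basis.

\begin{defn}\label{def:norm}
Let $V$ be a Stokes local system over $\mathbb K$, and let $U\subset\Sigma$ be open. A \emph{harmonic norm} on $U$ is a family of norms $N_z$ on $V_z$, for $z\in U\setminus D$, with the following properties.
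\begin{enumerate}
\item The functions $\log N_z(v)$, for nonzero flat $v$, are locally Lipschitz uniformly in $v$. Near $D$ the Lipschitz constant is $O(|z|^{-A})$ for some $A$.
\item Outside a finite set there is locally a flat basis $e_1,\ldots,e_n$, orthogonal for every $N_z$, with $d\log N_z(e_j)=\re\lambda_j$ for holomorphic one-forms $\lambda_j$. We call $\{\lambda_j\}$ the \emph{spectrum} of $N$.
\item On each non-Stokes ray there are a splitting $V=\bigoplus V_\fa$ of the Stokes filtration and norms $|\cdot|$ on the $V_\fa$ such that, uniformly as $z\to0$,
\[\log N_z\Bigl(\sum v_\fa\Bigr)=\max_\fa\bigl(\log|v_\fa|+\re\fa(z)\bigr)+O(1).\]
\end{enumerate}
\end{defn}

These properties persist under extension of the valued field.

\begin{lem}\label{lem:compare}
Let $N,N'$ be harmonic norms on $U$, with spectra $\{\lambda_j\}$ and $\{\lambda_j'\}$. Let $\phi_j$ be the logarithm of the operator norm of the identity $(\bigwedge^jV,N)\to(\bigwedge^jV,N')$. Then $\phi_j$ extends to a subharmonic function on $U$. At almost every point, the two spectra can be ordered so that
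\[d\phi_j-d\phi_{j-1}=\re(\lambda'_j-\lambda_j)\qquad(1\le j\le n).\]
\end{lem}

\begin{proof}
Take bases as in (2), and let $G_{JI}$ be the $j\times j$ minors of the constant matrix relating them. Then
\[\phi_j=\max_{I,J}\bigl(\log|G_{JI}|+\log N'(e'_J)-\log N(e_I)\bigr)\]
is a maximum of harmonic functions. By (1) it is continuous at the exceptional points, so it is subharmonic on $U\setminus D$.

At a given point, Gaussian elimination with pivots of maximal weighted absolute value produces maximizing pairs $(I_j,J_j)$ that increase with $j$. Where $\phi_j$ is differentiable, its differential equals that of any maximizing term. This gives the formula.

On a non-Stokes ray we have $V_\fa\subset\bigoplus_{\fb\le\fa}V'_\fb$, so $\phi_j$ is bounded above there by (3). By (1) it grows at most polynomially at the pole. The Phragm\'en--Lindel\"of principle, applied in thin sectors, shows that it is bounded above near the pole. So it extends subharmonically.
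\end{proof}

Harmonic norms arise as limits of harmonic metrics. Given $R_i\to\infty$, fix a nonprincipal ultrafilter. Let $\mathbb K$ be the ring of complex sequences with $\log^+|a_i|=O(R_i)$, modulo the kernel of $|a|=\lim|a_i|^{1/R_i}$. This is Robinson's field. It is algebraically closed, and its absolute value is non-archimedean and trivial on the constants.

\begin{lem}\label{lem:limit}
If $R_i\to\infty$ and $\chi(x_i,R_i)\to b$, then $(x_i)$ defines a point of $X(\mathbb K)$. Its Stokes local system has a harmonic norm on $\Sigma$, whose spectrum is the multiset of roots of $b$.
\end{lem}

\begin{proof}
The frames of Proposition \ref{prop:frame} define a point of $\widetilde X(\mathbb K)$, and so a Stokes local system $V$ over $\mathbb K$. Its vectors are represented by sequences $(v_i)$. Put
\[N_z(v)=\lim|v_i|_{g_i,z}^{1/R_i}.\]
A sequence of $g_i$-orthonormal bases at $z$ gives an orthogonal basis for $N_z$. Property (1) follows from the bounds on $|\theta|$ in Proposition \ref{prop:est}, and property (3) is the limit of \eqref{eq:ray}.

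For (2), take a point $z_0\notin D$ where the distinct roots $\lambda_a$ of $b$ do not meet. This excludes finitely many points. Choose a tangent direction on which the $\re\lambda_a$ take distinct values, and a small thin rhombus centred at $z_0$ with its long diagonal in that direction.

Each point of the rhombus lies on a path of two segments joining the ends of that diagonal. By Proposition \ref{prop:est}(3), all these paths are progressive for large $i$, with the same order. They define the same flat subspaces $V_a$. So the inequality of Lemma \ref{lem:cone} holds on the whole rhombus, and \eqref{eq:growth} gives
\[d\log|\pi_av|=R_i\re\lambda_a+o(R_i)\qquad(0\ne v\in V_a).\]
In the limit, the $V_a$ are orthogonal for every $N_z$, and $d\log N_z=\re\lambda_a$ on $V_a$. It remains to choose an orthogonal basis of each $V_a$ at $z_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:trop}}

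Proposition \ref{prop:homeo} gives the family of homeomorphisms, and Proposition \ref{prop:frame} gives one implication in (T1). The next two propositions complete the proof.

\begin{prop}
The map $\chi$ satisfies {\rm(T2)}.
\end{prop}

\begin{proof}
Take two sequences as in (T2), with limits $b$ and $b'$, that give the same limits for all $f\in\kk[X]$. They define points of $X(\mathbb K)$ and $X(\mathbb K')$ lying over the same point of the scheme $X$, and inducing the same absolute value on its residue field.

Any two valued extensions of a valued field embed isometrically over it in a common algebraically closed one. Over such a field the two points coincide, so their Stokes local systems are isomorphic. By Lemma \ref{lem:limit}, we obtain two harmonic norms on the same Stokes local system, whose spectra are the roots of $b$ and of $b'$.

The functions $\phi_j$ of Lemma \ref{lem:compare} are subharmonic on the compact surface $\Sigma$, hence constant. So the two spectra agree almost everywhere, and $b=b'$.
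\end{proof}

\begin{prop}
If $R_i\to\infty$ and $\log^+\|x_i\|\le A_0R_i$ for a constant $A_0$, then $\chi(x_i,R_i)$ is bounded.
\end{prop}

\begin{proof}
We first assume that $\chi(x_i,R_i)\to b$, and show that $|b|\le A_1$ for a constant $A_1$ depending only on $A_0$. In this step every constant depends only on $A_0$.

Let $V$ and $N$ be as in Lemma \ref{lem:limit}. By \eqref{eq:lift}, $V$ has a normalized frame whose matrix entries have absolute value at most $e^{AA_0}$. We use it to construct harmonic norms $N_\alpha$ on the discs $U_\alpha$ of a finite cover of $\Sigma$.

On a sector around each marked direction, give the frame vectors their standard norm, and put
\[N_\alpha\Bigl(\sum v_\fa\Bigr)=\max_\fa|v_\fa|e^{\re\fa}.\]
Choose neighbouring sectors to overlap away from the Stokes directions. The graded part of a transition matrix is invertible over $\kk$, so it is an isometry. Its other entries are weighted by factors $e^{\re(\fb-\fa)}$ with $\fb<\fa$, and these are at most $e^{-AA_0}$ near the pole. So the norms agree on the overlaps. They define a harmonic norm on a disc around the pole whose radius depends only on $A_0$.

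Cover the rest of $\Sigma$ by discs whose closures avoid $D$. On each of them take the constant norm obtained by transporting a standard norm along a fixed path. On all overlaps, $N_\alpha$ and $N_\beta$ differ by a bounded factor.

Fix $j$, and let $\phi_\alpha$ be the function $\phi_j$ of Lemma \ref{lem:compare} for the pair $(N_\alpha,N)$. These functions are subharmonic, and $|\phi_\alpha-\phi_\beta|\le C$. After shrinking the discs slightly, $T=\max_\alpha\sup\phi_\alpha$ is finite. Choose compact subsets of the $U_\alpha$ that still cover $\Sigma$. On one of them, $\sup(\phi_\alpha-T)\ge-C$.

Nonpositive subharmonic functions on a disc whose suprema on a fixed compact set are bounded below form a bounded set in $W^{1,1}_{\mathrm{loc}}$ \cite[\S3.2]{Hor}. Passing from disc to disc through the overlaps, we find that every $\phi_\alpha-T$ is bounded in $W^{1,1}_{\mathrm{loc}}(U_\alpha)$.

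On a disc where $N_\alpha$ is constant, Lemma \ref{lem:compare} now bounds the integral of $\sum|\lambda_j|$, where the $\lambda_j$ are the roots of $b$. This function is subharmonic, so the roots are bounded on a smaller disc. Since $B$ is finite dimensional, $|b|\le A_1$.

It remains to remove the assumption of convergence. Choose a point $m_0$ in each component of $M$. By Proposition \ref{prop:frame} we may increase $A_0$ so that $\log^+\|\Phi_R(m_0)\|\le A_0R$. We then take $A_1$ larger than every $|h(m_0)|$. For large $R$, the ball $\{\|x\|\le e^{A_0R}\}$ meets each component of $X(\C)$ in a connected set, by semialgebraic triviality at infinity.

Suppose that $|\chi(x_i,R_i)|\to\infty$ along a subsequence. By connectedness, these balls contain points $x_i'$ with $|\chi(x_i',R_i)|=A_1+1$. A convergent subsequence of these values contradicts the first step.
\end{proof}

\end{document}
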